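\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\ce}{\mathbf K}
\newcommand{\cf}{\mathbf F}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\iu}{\mathrm i}

\title[Non-existence of weak solutions]{Non-existence of weak solutions and an infinite duality gap for conservation laws with a convex entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We exhibit a system of six conservation laws in two space dimensions, and an initial datum, for which the Cauchy problem has no solution in the sense of distributions. The flux is real-analytic on the whole of $\R^6$, grows at most linearly, and admits a strictly convex entropy. The datum is compactly supported, smooth away from one point, H\"older continuous with every exponent below one, and arbitrarily small in amplitude and total variation. Near that point there is no locally integrable weak solution, admissible or not, on any time interval. The obstruction is not a growth of the amplitude: the datum is a limit of smooth data whose solutions are global, smooth and uniformly small. Instead, a weak solution would produce a measurable solution to a variant of Tsirelson's equation. As an application, we show that measure-valued solutions cannot be avoided in the general theory, and that Brenier's duality scheme can have an infinite gap on every time interval.
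\end{abstract}
\maketitle

Keywords: hyperbolic conservation laws, convex entropy, non-existence, measure-valued solution, convex duality, Tsirelson's equation

\textbf{MSC [2020] 35L65, 35A01, 35D30, 49N15}

\section{Introduction}

Much of the theory of nonlinear evolutionary PDEs is concerned with choosing one weak solution among many. Dafermos \cite{Daf} proposed to prefer those that dissipate the total entropy at the highest rate. Brenier \cite{Br} proposed to minimize the time integral of the total entropy, and discovered that this leads to a concave dual problem. Vorotnikov \cite{V25} introduced time-dependent weights into this scheme. For a class of equations with a formally conserved convex entropy, he proved a form of Dafermos' principle and solvability of the dual problem; see also \cite{V26} for compressible fluids. He observes in \cite{V25} that the primal problem might have no solution, and that the scheme has yet to be understood for general multidimensional systems of conservation laws
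\begin{equation}\label{e:cl}
\p_t u+\sum_{j=1}^d\p_j\cf_j(u)=0,\qquad u(0,\cdot)=u_0,
\end{equation}
that possess a strictly convex entropy.

Behind all selection principles lies a more basic question, cf. \cite{B03,FKMT}: \emph{does \eqref{e:cl} have a weak solution at all?} Such systems are symmetric hyperbolic \cite{God,FL}, so data in $H^s$, $s>1+d/2$, generate classical solutions for a short time \cite{Kato}. Global weak solutions exist for scalar equations \cite{Kr}, and for one-dimensional strictly hyperbolic systems when the total variation is small \cite{Gl,BB}. For the equations of fluid mechanics, convex integration produces weak solutions in abundance \cite{DS,W,BM}. In particular, every finite-energy datum for the incompressible Euler system has very recently been shown to generate a global admissible solution \cite{Eu}. On the other hand, the computations in \cite{FKMT} suggest that the natural approximations of \eqref{e:cl} converge merely to measure-valued solutions in the sense of DiPerna \cite{DP}. This leaves open whether a genuine weak solution could always be obtained by other means.

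Several negative results are known. In several dimensions, $BV$ estimates fail \cite{Ra,DL}. In one dimension, the variation can be strongly amplified and the amplitude can blow up \cite{JMR,Je}, and large Riemann data can lead to concentration \cite{KK}; see \cite{B23} for a survey. The closest work is Bressan's example \cite{B03}. For a two-dimensional system with a Lipschitz flux and discontinuous bounded data, he used infinitely many shears to destroy the compactness of the natural approximate solutions. These results show that particular estimates, approximations or classes of solutions break down. It is harder to rule out \emph{all} distributional solutions, since these need not obey any a priori bound.

In this paper we answer the question in the negative, in every dimension $d\ge2$. We write down a system \eqref{e:cl} of six equations whose flux and strictly convex entropy are real-analytic on $\R^6$, with $|\cf_j(u)|\le|u|$ (Proposition \ref{p:sys}). We then construct an arbitrarily small, compactly supported datum that belongs to $W^{1,1}$ and to $C^\alpha$ for all $\alpha<1$ (Proposition \ref{p:dat}). Our main result (Theorem \ref{t:main}) states that \emph{this Cauchy problem has no locally integrable weak solution, even locally in space and time}. No entropy condition and no boundedness are imposed on the solution. To the best of our knowledge, no example of this kind has appeared before. At the same time, the datum is a limit of smooth data whose solutions stay smooth and small forever (Proposition \ref{p:app}). Thus global measure-valued solutions exist and the value of Brenier's dual problem is finite, whereas the primal problem has no competitor and Dafermos' criterion has nothing to select from.

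Let us describe the mechanism. Four of the unknowns are passive and serve as switches. They decide which of the other two unknowns moves, where, and in which direction. The moving unknown is delayed by the resting one. Each such move is governed by a linear equation, so its outcome is the same for all weak solutions. The key algebraic observation is that the two unknowns can exchange roles while sharing one convex entropy, namely $\sqrt{1+c_1^2+c_2^2}$. This permits feedback. We arrange infinitely many moves that accumulate at the initial time, and each pair of them transforms a certain phase function into many rotated copies of itself. Since there is no first move, the phase must be infinitely oscillatory at every stage, which is impossible for a measurable function. This last argument is Tsirelson's \cite{Ts}, in the discrete form studied by Yor \cite{Yor}; it was invented to show that a stochastic differential equation may have no strong solution. The use of infinitely many rearrangements at shrinking scales is borrowed from \cite{B03,Dep}.

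Our system is designed for the purpose and is not strictly hyperbolic. We make no claim about gas dynamics, about $d=1$, or about data that are smooth everywhere.

The paper is organized as follows. In Section \ref{s:tr} we solve the linear equation that describes one move. The system is introduced in Section \ref{s:sys} and the datum in Section \ref{s:dat}. In Section \ref{s:non} we prove the main theorem. Section \ref{s:app} contains the applications to measure-valued solutions and to duality. In Appendix \ref{a:ts} we prove the version of Tsirelson's argument that we need.

\section{Transport through a resting medium}\label{s:tr}

For a scalar or a vector $e$ we set $\jb e:=\sqrt{1+|e|^2}$. The notation $f\lesssim g$, or $f=O(g)$, means $|f|\le Cg$ with a constant that is independent of the indices $n$, $n_0$, $N$ below.

\begin{lemma}[One move]\label{l:move}
Let $I=(\tau_-,\tau_+)$ and $J$ be open intervals, and let $0\le a\in C_c^\infty(I)$. Set $\sigma(\tau):=\int_{\tau_-}^\tau a$ and $\ell:=\sigma(\tau_+)$. Assume that $e\in L^1_{loc}(J)$, $c\in L^1_{loc}(I\times J)$ and $r:=c/\jb e$ satisfy
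\begin{equation}\label{e:lin}
\p_\tau c+a(\tau)\,\p_x r=0
\end{equation}
in the sense of distributions. Then $r$ coincides with a function $r_-(x)$ for $\tau$ near $\tau_-$. Moreover, for a.e. $(\tau,x)$ with $[x-\ell,x]\subset J$,
\begin{equation}\label{e:foot}
r(\tau,x)=r_-(x'),\quad\text{where $x'\in[x-\ell,x]$ is defined by }\int_{x'}^x\jb e=\sigma(\tau).
\end{equation}
\end{lemma}

\begin{proof}
The first claim holds because $a$ vanishes near $\tau_-$. Fix $x_0\in J$ and let
$$Z(x):=\int_{x_0}^x\jb e,\qquad Z_k(x):=\int_{x_0}^x\min\{\jb e,k\}.$$
These functions are increasing, and $Z_k\to Z$ locally uniformly. Take $\psi=\psi(\tau,z)\in C_c^\infty(I\times Z(J))$. For large $k$ the Lipschitz functions $\psi(\tau,Z_k(x))$ are supported in a fixed compact subset of $I\times J$, so we can test \eqref{e:lin} with them. Since $|rZ_k'|\le|c|$, dominated convergence gives
$$\iint(\p_\tau\psi+a\,\p_z\psi)(\tau,Z(x))\;r\,\jb e\,dx\,d\tau=0.$$
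The map $Z$ is locally absolutely continuous and has a Lipschitz inverse. Changing variables, we see that $R(\tau,Z(x)):=r(\tau,x)$ is a locally integrable solution of $\p_\tau R+a\,\p_zR=0$. Hence $R$ is constant along the curves $z-\sigma(\tau)=\mathrm{const}$, which is \eqref{e:foot}.
\end{proof}

\begin{remark}[Delay]\label{r:delay}
Suppose that $e$ vanishes outside an interval $(x_1,x_2)$, and let $\mu:=\int(\jb e-1)\,dx$. Consider the end of the move, when $\sigma=\ell$, and a point $x\ge x_2$. If $x-\ell+\mu\le x_1$, then $x'=x-\ell+\mu$. Otherwise both $x'$ and $x-\ell+\mu$ exceed $x_1$. Consequently, if the initial profile $c_-$ vanishes to the right of $x_1$, then the final profile is
$$c_+(x)=c_-(x-\ell+\mu),\qquad x\ge x_2.$$
In other words, a profile that has crossed the medium is intact but is delayed by $\mu$.
\end{remark}

\section{The system}\label{s:sys}

We work in the plane, with coordinates $(x,y)$ and $\p_1=\p_x$, $\p_2=\p_y$. The unknown is $u=(b,U)\in\R^6$, where $b=(b_{ij})_{i,j=1,2}$ and $U=(U_1,U_2)$. Put
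$$a_{ij}:=\tfrac14\left(e^{b_{ij}}-1\right)>-\tfrac14,\qquad s_i:=a_{i1}+a_{i2}>-\tfrac12 .$$
We parametrize $U$ by a vector $c=(c_1,c_2)\in\R^2$ as follows:
\begin{equation}\label{e:Uc}
r_1:=\frac{c_1}{\jb{c_2}},\qquad r_2:=\frac{c_2}{\jb{c_1}},\qquad U_i=c_i+s_ir_i .
\end{equation}
Our system reads (there is no summation over repeated indices)
\begin{equation}\label{e:sys}
\begin{aligned}
\p_tb_{ij}+\p_jb_{ij}&=0, && i,j=1,2,\\
\p_tU_i+\p_1(a_{i1}r_i)+\p_2(a_{i2}r_i)&=0, && i=1,2.
\end{aligned}
\end{equation}
With $D_j:=\p_t+\p_j$ it takes the form
\begin{equation}\label{e:sysD}
D_jb_{ij}=0,\qquad \p_tc_i+D_1(a_{i1}r_i)+D_2(a_{i2}r_i)=0 .
\end{equation}

\begin{proposition}[Flux and entropy]\label{p:sys}
Relations \eqref{e:Uc} define $c$ as a real-analytic function of $u\in\R^6$, and $|c|\le2|U|$. Thus \eqref{e:sys} is a system of the form \eqref{e:cl} with real-analytic fluxes $\cf_j:\R^6\to\R^6$, and these satisfy $|\cf_j(u)|\le|u|$. The function
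\begin{equation}\label{e:ent}
\ce(u):=\jb c+\sum_is_i\jb{r_i}-1+\sum_{i,j}\left(\tfrac12b_{ij}^2-\tfrac14b_{ij}\right)
\end{equation}
is an entropy of this system. Its Hessian with respect to $u$ is positive definite everywhere, and $\ce\ge\ce(0)=0$.
\end{proposition}

\begin{proof}
The map $c\mapsto z:=c/\jb c$ is an analytic diffeomorphism of $\R^2$ onto the open unit disc. With $\omega:=\sqrt{1-|z|^2}$ we have
$$c_i=\frac{z_i}\omega,\qquad r_i=\frac{z_i}{\sqrt{1-z_i^2}},\qquad z_i=\frac{r_i}{\jb{r_i}} .$$
Therefore $U=\nabla_z\Phi$, where
$$\Phi(b,z):=-\sqrt{1-|z|^2}-\sum_is_i\sqrt{1-z_i^2}.$$
The Hessian $G$ of the first term is positive definite, and $G^{-1}=\omega(I-z\otimes z)$. By the Cauchy--Schwarz inequality,
$$\xi_i^2\le\omega(1-z_i^2)\,G\xi\cdot\xi\le(1-z_i^2)^{3/2}\,G\xi\cdot\xi,\qquad\xi\in\R^2 .$$
Since $s_i>-\frac12$, it follows that
$$\nabla_z^2\Phi\,\xi\cdot\xi=G\xi\cdot\xi+\sum_is_i(1-z_i^2)^{-3/2}\xi_i^2>0,\qquad\xi\ne0.$$
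Hence, for fixed $b$, the map $c\mapsto U$ is an injective local diffeomorphism. It is proper because $|U_i|\ge|c_i|/2$, so it is onto. The inverse is analytic in $(b,U)$ by the implicit function theorem. Moreover, $|a_{ij}|\le1+s_i$ and $(1+s_i)|r_i|\le|U_i|$, which gives $|\cf_j(u)|\le|u|$.

For a smooth solution we have $D_ja_{ij}=0$. Multiplying the second equation in \eqref{e:sysD} by $z_i=c_i/\jb c=r_i/\jb{r_i}$ and summing over $i$, we get
$$\p_t\jb c+\sum_{i,j}D_j\big(a_{ij}\jb{r_i}\big)=0.$$
This pointwise computation shows that $\ce$ is an entropy, with the entropy fluxes $q_j=\sum_i\big(a_{ij}\jb{r_i}+\frac12b_{ij}^2-\frac14b_{ij}\big)$.

Finally, evaluating at the critical point $z=c/\jb c$, we find
$$\jb c+\sum_is_i\jb{r_i}=\max_{|z|<1}\big[U\cdot z-\Phi(b,z)\big].$$
For each $z$ the bracket is convex in $(b,U)$, because $s_i$ is convex in $b$. So the maximum is convex. Its Hessian in $U$ alone is $(\nabla_z^2\Phi)^{-1}$, which is positive definite. Adding $\frac12|b|^2$ therefore makes the full Hessian positive definite. Choosing $z=0$ and using $a_{ij}\ge b_{ij}/4$, we obtain $\ce\ge0$.
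\end{proof}

In particular, \eqref{e:sys} is symmetrizable hyperbolic on the whole of $\R^6$, cf. \cite{God,FL}. Since the flux grows at most linearly, the weakest usual notion of solution makes sense.

\begin{definition}[Weak solutions]\label{d:weak}
Let $T>0$ and let $B\subset\R^2$ be open. A function $u\in L^1_{loc}([0,T)\times B;\R^6)$ is a \emph{weak solution} on $[0,T)\times B$ with datum $u_0$ if
\begin{equation}\label{e:weak}
\int_0^T\!\!\int_B\Big[(u-u_0)\cdot\p_t\psi+\sum_j\cf_j(u)\cdot\p_j\psi\Big]\,dx\,dy\,dt=0
\end{equation}
for all $\psi\in C_c^\infty([0,T)\times B;\R^6)$.
\end{definition}

We will mostly use the coordinates $(\tau,x,y)$, where $\tau:=t-x-y$. The operators $\p_t,D_1,D_2$ then become $\p_\tau,\p_x,\p_y$. Thus \eqref{e:sysD} says that $a_{i1}=a_{i1}(\tau,y)$, $a_{i2}=a_{i2}(\tau,x)$, and
\begin{equation}\label{e:c}
\begin{aligned}
\p_\tau c_1+\p_x\Big(a_{11}\frac{c_1}{\jb{c_2}}\Big)+\p_y\Big(a_{12}\frac{c_1}{\jb{c_2}}\Big)&=0,\\
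\p_\tau c_2+\p_x\Big(a_{21}\frac{c_2}{\jb{c_1}}\Big)+\p_y\Big(a_{22}\frac{c_2}{\jb{c_1}}\Big)&=0 .
\end{aligned}
\end{equation}
Suppose that on some interval of $\tau$ only one of the four coefficients is non-zero. Then one component of $c$ is at rest. By Fubini's theorem, the other one solves \eqref{e:lin} on a.e. horizontal line or on a.e. vertical line.

\section{The initial datum}\label{s:dat}

The construction consists of stages indexed by $n\ge n_0$, where $n_0$ is large. Stage $n$ takes place for $\frac1n<\tau<\frac1{n-1}$, so it \emph{follows} stage $n+1$. Its parameters are
\begin{equation}\label{e:par}
L_n:=32^{-n},\qquad A_n:=n^4L_n,\qquad M_n:=n^2,\qquad h_n:=(n!)^{-2}.
\end{equation}
They play the roles of a size, an amplitude, a number of copies and a wavelength. Note that $h_{n-1}=M_nh_n$, and that $h_n$ decays faster than any exponential. When $n$ is fixed we write $L,A,M,h$.

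Let $i(n)=1$ for odd $n$ and $i(n)=2$ for even $n$. At stage $n$ we call $c_{i(n)}$ the \emph{moving} component and $c_{i(n+1)}$ the \emph{resting} component.

\subsection{The switches}
Define the horizontal and vertical \emph{corridors}
$$H_n:=\R\times J_n,\qquad V_n:=J_n\times\R,\qquad\text{where } J_n:=\left(\tfrac12L_n,\tfrac52L_n\right).$$
The intervals $J_n$ are pairwise disjoint. Fix $\chi\in C_c^\infty((\frac12,\frac52))$ with $0\le\chi\le1$ and $\chi=1$ on $[\frac34,\frac94]$. Let $\beta_n$ and $\tilde\beta_n$ be smooth non-negative functions with unit integral, compactly supported in the interior of the first and of the second half of $(\frac1n,\frac1{n-1})$, respectively. We choose them of size $O(n^2)$, with derivatives $O(n^4)$. Put
$$\ell_n:=\tfrac32(L_{n-1}-L_n)+A_n^2L_n,$$
\begin{equation}\label{e:a}
\begin{aligned}
a_{i1}(\tau,y)&:=\sum_{n\ge n_0,\ i(n)=i}3L_n\,\beta_n(\tau)\,\chi(y/L_n),\\
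a_{i2}(\tau,x)&:=\sum_{n\ge n_0,\ i(n)=i}\ell_n\,\tilde\beta_n(\tau)\,\chi(x/L_n),
\end{aligned}
\end{equation}
and $b_{ij}:=\log(1+4a_{ij})$. Then $D_jb_{ij}=0$. Stage $n$ consists of two \emph{moves}, which we name after their corridors. During the move $H_n$ the moving component travels to the right inside $H_n$, by at most $3L_n$. During the move $V_n$ it travels upwards inside $V_n$, by at most $\ell_n$.

\subsection{The profiles}
Fix $0\le E\in C_c^\infty((1,2))$ with $\int E^2=1$ and $E=1$ near $\frac32$. For each $n$ we need three more smooth functions.
\begin{itemize}
\item A cut-off $\zeta_n\in C_c^\infty((0,1))$ with $0\le\zeta_n\le1$, $\zeta_n=1$ on $[\frac1M,1-\frac1M]$, and $|\zeta_n'|\lesssim M$.
\item A $1$-periodic sawtooth $p_n$ with $0\le p_n\le1$ and $|p_n'|\lesssim M$, such that $p_n(\xi)=\xi-\lfloor\xi\rfloor$ whenever $\operatorname{dist}(\xi,\Z)\ge\frac1M$.
\item A $1$-periodic staircase $k_n$ with $0\le k_n\le M$, $|k_n'|\lesssim M^4$ and $\int_0^1|k_n'|\le2M$, such that $k_n(\xi)=\lfloor M\xi\rfloor$ for all $\xi\in(0,1)$ outside a set of measure at most $M^{-2}$.
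\end{itemize}
The last two are obtained by convolving the corresponding discontinuous functions with even mollifiers of radii $M^{-1}$ and $\frac12M^{-3}$. Define $P_n,Q_n\ge0$ by
\begin{align}
\jb{P_n(x,y)}-1&=A^2E\Big(\frac xL+3\Big)^2E\Big(\frac yL\Big)^2\left[1+\frac{M^2h}{A^2L}\,\zeta_n\Big(\frac{y-\frac32L}h\Big)\,p_n\Big(\frac xh\Big)\right],\label{e:P}\\
\jb{Q_n(x,y)}-1&=A^2\chi\Big(\frac xL\Big)^2E\Big(\frac yL-2\Big)^2\left[1-\frac h{A^2L}\,k_n\Big(\frac xh\Big)\right].\label{e:Q}
\end{align}
We take $n_0$ so large that the following holds for all $n\ge n_0$: both square brackets lie in $[\frac12,2]$; $A_n,P_n,Q_n\le1$; $7L_n<\frac1n$; and $E(y/L)=1$ for $|y-\frac32L|\le Mh$. In particular, $\ell_n\le2L_{n-1}$. Observe that
\begin{equation}\label{e:supp}
\operatorname{supp}P_n\subset(-2L_n,-L_n)\times(L_n,2L_n),\qquad\operatorname{supp}Q_n\subset J_n\times(3L_n,4L_n).
\end{equation}
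The first rectangle lies in $H_n$, the second lies in $V_n$, and neither meets any other corridor.

Denoting by $\mathbf e_1,\mathbf e_2$ the standard basis of $\R^2$, we define the datum by
\begin{equation}\label{e:dat}
c^0:=\sum_{n\ge n_0}\big(P_n\mathbf e_{i(n)}+Q_n\mathbf e_{i(n+1)}\big),\qquad u_0:=\big(b|_{\tau=-x-y},\;c^0\big).
\end{equation}

\begin{proposition}[Regularity of the datum]\label{p:dat}
The function $u_0$ is smooth on $\R^2\setminus\{0\}$ and is supported in a disc of radius $O(1/n_0)$. It belongs to $W^{1,1}(\R^2)$ and to $C^\alpha(\R^2)$ for every $\alpha\in(0,1)$. Its norm in each of these spaces tends to zero as $n_0\to\infty$.
\end{proposition}

\begin{proof}
The datum is a sum of contributions of the individual stages, and the $n$-th one is supported within distance $O(1/n)$ of the origin. It suffices to show that these contributions are smooth and have summable norms. We use the inequality $[f]_{C^\alpha}\lesssim\|f\|_\infty^{1-\alpha}\|\nabla f\|_\infty^\alpha$.

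The contribution to $b$ is smooth, of size $O(n^2L)$, with gradient $O(n^2)$. Its support has area $O(n^{-2}L)$. Its norms are therefore summable.

Solving $\jb P-1=m$ gives $P=\sqrt{m(2+m)}$. The cut-offs in \eqref{e:P} and \eqref{e:Q} are squared, so each of $P_n,Q_n$ has the form $A\,\Psi(x/L,y/L,\varpi)$. Here $\varpi$ is the corresponding square bracket, and $\Psi$ is smooth, with $C^1$ norm bounded uniformly in $n$ for $\varpi\in[\frac12,2]$. The function $A\,\Psi(x/L,y/L,1)$ is $O(n^4L)$ and has gradient $O(n^4)$. The remainder is $O(C^nh)$ and has gradient $O(C^n)$, for an absolute constant $C$. Hence
$$\|P_n\|_{C^\alpha}+\|Q_n\|_{C^\alpha}\lesssim n^4L_n^{1-\alpha}+C^nh_n^{1-\alpha},$$
which is summable. The bracket in \eqref{e:P} is constant outside a strip of width $h$, so $\|\nabla P_n\|_{L^1}\lesssim n^4L^2+C^nh$. Finally, the bound $\int_0^1|k_n'|\le2M$ yields
$$\|\nabla Q_n\|_{L^1}\lesssim n^4L^2+\frac M{AL}\,L^2=n^4L^2+n^{-2}.$$
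These bounds are summable as well.
\end{proof}

\section{Non-existence of weak solutions}\label{s:non}

\begin{theorem}[Non-existence]\label{t:main}
Let $u_0$ be given by \eqref{e:dat}. For every $T>0$ and every open neighbourhood $B$ of the origin, system \eqref{e:sys} has no weak solution on $[0,T)\times B$ with datum $u_0$.
\end{theorem}

Throughout the proof we assume that $u=(b,U)$ is such a solution. We first pass to the coordinates $(\tau,x,y)$.

The equations for $b$ are linear transport equations with constant coefficients. So, after shrinking $T$ and $B$, the function $b$ is the one defined by \eqref{e:a}. We extend it to $t<0$ by the same formula, and we set $c:=c^0$ for $t<0$. By \eqref{e:supp}, on the supports of $P_n$ and $Q_n$ the coefficients $a_{ij}$ vanish unless $\tau>\frac1n$, and in that case $t\ge\frac1n-7L_n>0$. Therefore $a_{ij}r_i=0$ and $U=c^0$ for $t<0$. Together with \eqref{e:weak}, this shows that the extended function solves \eqref{e:sys} in $(-\infty,T)\times B$.

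Choose $\delta<T/5$ such that $S:=(-\delta,\delta)^2\subset B$. Then $c$ is a locally integrable solution of \eqref{e:c} for $|\tau|<3\delta$ and $(x,y)\in S$, and $c=c^0$ for $\tau<-2\delta$. From now on all sets are intersected with $S$, and all identities hold almost everywhere. We only consider $n$ so large that $\frac1{n-1}<\delta$ and $3L_{n-1}<\delta$. Between two consecutive moves there is an interval of $\tau$ on which $c$ does not change, so its values just before and just after a move are well defined.

\begin{lemma}[Contents of the corridors]\label{l:cor}
\begin{enumerate}
\item[(i)] Just before the move $H_n$, in the corridor $H_n$, the moving component equals $P_n$ and the resting component vanishes outside $J_{n+1}\times J_n$.
\item[(ii)] Just before the move $V_n$, in the corridor $V_n$, the resting component equals $Q_n$ and the moving component vanishes outside $J_n\times J_n$.
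\end{enumerate}
\end{lemma}

\begin{proof}
The coordinate axes and the boundaries of the corridors cut $S$ into countably many open rectangles. Each rectangle lies in at most two corridors and is disjoint from the others. By \eqref{e:c}, on such a rectangle $c$ can change only during the corresponding moves, and only in the component that is moving.

(i) On $H_n$ we have $c^0=P_n\mathbf e_{i(n)}$. Before the move $H_n$, changes inside $H_n$ can have occurred only on the crossings $J_m\times J_n$ with $m>n$, during the moves $V_m$. For $m=n+1$ they affect only $c_{i(n+1)}$, which is the resting component of stage $n$.

Let $m\ge n+2$. The set $J_m\times(\frac14L_n,\infty)$ meets neither the support of $c^0$ nor the corridor of any move that precedes $V_m$. So $c=0$ there just before the move $V_m$. Since $\ell_m\le2L_{n+1}<\frac14L_n$, Lemma \ref{l:move} shows that $c$ remains zero on $J_m\times J_n$.

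(ii) On $V_n$ we have $c^0=Q_n\mathbf e_{i(n+1)}$. Before the move $V_n$, changes inside $V_n$ can have occurred only on $J_n\times J_m$ with $m\ge n$, during the moves $H_m$. For $m=n$ they affect only $c_{i(n)}$.

Let $m>n$. The set $(\frac14L_n,\infty)\times J_m$ meets neither the support of $c^0$ nor the corridor of any move that precedes $H_m$. Since $3L_m<\frac14L_n$, Lemma \ref{l:move} shows that $c$ remains zero on $J_n\times J_m$.
\end{proof}

Thus stage $n$ inherits only one unknown object from the past, namely the resting component on $J_{n+1}\times J_n$. Denote it by $e_n$, and let
$$\mu_n(y):=\int_{J_{n+1}}\big(\jb{e_n(x,y)}-1\big)\,dx,\qquad y\in J_n,$$
be the delay that it causes in the row $y$. We set $\mu_n=0$ outside $J_n$. Note that $e_{n-1}$ is the moving component of stage $n$ on $J_n\times J_{n-1}$, taken just after the move $V_n$.

\begin{lemma}[Outcome of one stage]\label{l:stage}
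We have $0\le\mu_n\le L_n/32$. On $J_n\times J_{n-1}$,
\begin{equation}\label{e:out}
e_{n-1}(x,y)=P_n\big(x-3L+\mu_n(\hat y),\,\hat y\big),\qquad\hat y:=y-\tfrac32(L_{n-1}-L_n)-h\,k_n(x/h).
\end{equation}
\end{lemma}

\begin{proof}
We begin with a bound that needs no information about $e_n$. Let $g$ be the moving component in $V_n$ between the two moves of stage $n$. By Lemma \ref{l:cor}(i), Lemma \ref{l:move} applies to the move $H_n$ with $r_-=P_n$. The resting component vanishes on $J_n\times J_n$, so there $g$ coincides with the final value of $r$, and $|g|\le\sup P_n\le1$. By Lemma \ref{l:cor}(ii), $g=0$ in the rest of $V_n$, and Lemma \ref{l:move} applies to the move $V_n$ with $e=Q_n$ and $r_-=g$. Since $Q_n=0$ on $J_n\times J_{n-1}$, we get $|e_{n-1}|\le1$. The same argument at stage $n+1$ gives $|e_n|\le1$. Hence $\mu_n\le\frac12|J_{n+1}|=L/32$.

Now we apply Remark \ref{r:delay} to the move $H_n$. In the rows where $P_n$ is not identically zero we have $\chi(y/L)=1$, so $\ell=3L$. Consequently,
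$$g(x,y)=P_n\big(x-3L+\mu_n(y),\,y\big)\quad\text{in }V_n .$$
This vanishes unless $\frac{31}{32}L<x<2L$. In those columns $\chi(x/L)=1$, so the move $V_n$ has $\ell=\ell_n$, and by \eqref{e:Q} its delay is
$$\int\big(\jb{Q_n(x,y)}-1\big)\,dy=A^2L-h\,k_n(x/h).$$
The profile $g$ lies below the support of $Q_n$, and the rows $y\in J_{n-1}$ lie above it. So Remark \ref{r:delay} gives $e_{n-1}(x,y)=g(x,\hat y)$. In the other columns both sides of this identity vanish.
\end{proof}

We fix Borel representatives of the functions $\mu_n$ with values in $[0,L_n/32]$. The choice does not affect \eqref{e:out}, because $(x,y)\mapsto(x,\hat y)$ preserves the Lebesgue measure. Define the \emph{phases}
$$\theta_n(s):=\frac{\mu_n(\frac32L_n+h_ns)-3L_n}{h_n},\qquad w_n(s):=e^{2\pi\iu\theta_n(s)} .$$

\begin{lemma}[Recursion for the phases]\label{l:rec}
There are real constants $\gamma_n$ such that the operators
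\begin{equation}\label{e:T}
(\mathcal T_nw)\Big(\frac{j+s}{M_n}\Big):=e^{2\pi\iu(\gamma_n+j/M_n)}\,w(s),\qquad s\in(0,1),\quad j=0,\dots,M_n-1,
\end{equation}
satisfy $\|w_{n-1}-\mathcal T_nw_n\|_{L^1(0,1)}\lesssim1/M_n$.
\end{lemma}

\begin{proof}
We compute $\mu_{n-1}(y)$ at
$$y=\tfrac32L_{n-1}+h_{n-1}\frac{j+s}M=\tfrac32L_{n-1}+h(j+s).$$
The right-hand side of \eqref{e:out} vanishes for $x\notin J_n$, so we may integrate over all $x\in\R$. Write $x=h(\xi+l)$ with $\xi\in[0,1)$ and $l\in\Z$. By periodicity of $k_n$,
$$\hat y=\tfrac32L+hs_\xi,\qquad s_\xi:=j+s-k_n(\xi),$$
does not depend on $l$. Moreover, $|s_\xi|\le M$, so $E(\hat y/L)=1$. Formulas \eqref{e:out} and \eqref{e:P} yield
$$\mu_{n-1}(y)=A^2\int_0^1\left[1+\frac{M^2h}{A^2L}\,\zeta_n(s_\xi)\,p_n\big(\xi+\theta_n(s_\xi)\big)\right]\,h\sum_{l\in\Z}E\Big(\frac{h(\xi+l)+\mu_n(\hat y)}L\Big)^2d\xi .$$
The last factor is a Riemann sum with step $h$ for $\int E(x/L)^2\,dx=L$. Its error is at most $h$ times the total variation of $E^2$, whatever the value of $\mu_n(\hat y)$. The square bracket is at most $2$, and $A\le1$. Therefore
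$$\mu_{n-1}(y)=A^2L+M^2h\int_0^1\zeta_n(s_\xi)\,p_n\big(\xi+\theta_n(s_\xi)\big)\,d\xi+O(h).$$
Replacing $k_n(\xi)$ by $\lfloor M\xi\rfloor$ changes the integral by $O(M^{-2})$. After this replacement $s_\xi=s$ for $\xi\in[\frac jM,\frac{j+1}M)$, and $\zeta_n(s_\xi)=0$ for all other $\xi$. Set $\gamma_n:=(A_n^2L_n-3L_{n-1})/h_{n-1}$. Since $h_{n-1}=Mh$, we arrive at
\begin{equation}\label{e:rec}
\theta_{n-1}\Big(\frac{j+s}M\Big)=\gamma_n+\zeta_n(s)\,M\int_{j/M}^{(j+1)/M}p_n\big(\xi+\theta_n(s)\big)\,d\xi+O\Big(\frac1M\Big).
\end{equation}

Call the pair $(j,s)$ good if $\zeta_n(s)=1$ and the interval $\theta_n(s)+[\frac jM,\frac{j+1}M]$ is at distance at least $\frac1M$ from $\Z$. For good pairs \eqref{e:rec} becomes
$$\theta_{n-1}\Big(\frac{j+s}M\Big)=\gamma_n+\frac jM+\theta_n(s)+O\Big(\frac1M\Big)\pmod1,$$
so $|w_{n-1}-\mathcal T_nw_n|\lesssim1/M$ at the point $(j+s)/M$. The first condition fails on a set of $s$ of measure at most $2/M$. For each $s$, the second one fails for at most four values of $j$. Thus the remaining points $(j+s)/M$ form a set of measure at most $6/M$, and there $|w_{n-1}-\mathcal T_nw_n|\le2$.
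\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The functions $w_n$ are measurable, have modulus one, and are defined for all large $n$. By Lemma \ref{l:rec},
$$\sum_n\|w_{n-1}-\mathcal T_nw_n\|_{L^1(0,1)}\lesssim\sum_nn^{-2}<\infty .$$
By Proposition \ref{p:ts}, no such sequence exists.
\end{proof}

\begin{remark}[Other domains and other data]
The obstruction is local. Hence the theorem holds on the torus $\mathbb T^2$, and for every datum that agrees with $u_0$ near the origin. In particular, the data that admit no weak solution are dense in $L^p(\R^2;\R^6)$ for $1\le p<\infty$.

For $d\ge3$, set $\cf_j=0$ for $j\ge3$, and multiply $u_0$ by a smooth cut-off in the additional variables that equals one near zero. Almost every two-dimensional slice of a weak solution is a weak solution, so again there is none.
\end{remark}

\section{Applications to measure-valued solutions and duality}\label{s:app}

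We first show that Theorem \ref{t:main} is not caused by a growth of the amplitude. Let $u_0^N$ be the datum obtained by keeping only the stages $n_0\le n\le N$ in \eqref{e:a} and \eqref{e:dat}. By the proof of Proposition \ref{p:dat}, $u_0^N\in C_c^\infty(\R^2;\R^6)$, and $u_0^N\to u_0$ in $W^{1,1}$ and in $C^\alpha$ for every $\alpha<1$.

\begin{proposition}[Global smooth approximations]\label{p:app}
System \eqref{e:sys} has a smooth solution $u^N$ on $[0,\infty)\times\R^2$ with datum $u_0^N$. It has compact support on bounded time intervals, and
$$\sup_N\|u^N\|_{L^\infty([0,\infty)\times\R^2)}\lesssim n_0^4\,32^{-n_0}.$$
\end{proposition}

\begin{proof}
There are now finitely many moves. Let $c$ be equal to the truncated $c^0$ for $\tau\le\frac1N$, and continue it through each move by formula \eqref{e:foot}. The point $x'$ in that formula depends smoothly on all the variables. So $c$ is a smooth solution of \eqref{e:c} on $\R^3$, supported in a fixed compact set of $(x,y)$.

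The proofs of Lemmas \ref{l:cor} and \ref{l:stage} apply in the whole plane, with $e_N=0$. They show that during a move of stage $n$, in the corresponding corridor, the moving component has the form $r\jb e$ with $|r|\le\sup P_n\lesssim A_n$ and $|e|\le1$. Nothing else changes during the move. Since also $Q_n\lesssim A_n$ and $|b|\lesssim n_0^2L_{n_0}$, the bound follows.

All motion is directed to the right or upwards. Hence the changes at stage $n$ take place in the half-plane $x+y\ge-2L_n$, where $t\ge\frac1n-2L_n>0$. Therefore the solution takes the value $u_0^N$ at $t=0$.
\end{proof}

Recall that a measure-valued solution \cite{DP} is a Young measure $\nu=(\nu_{t,x,y})$ on $\R^6$ that satisfies \eqref{e:weak} with $u$ and $\cf_j(u)$ replaced by their averages with respect to $\nu$.

\begin{corollary}[Measure-valued solutions are unavoidable]
The datum $u_0$ generates a global measure-valued solution that is supported in a ball of radius $O(n_0^432^{-n_0})$ and satisfies the entropy balance with equality. No measure-valued solution with this datum consists of Dirac masses a.e. on a set $(0,T)\times B$, where $B$ is a neighbourhood of the origin. No subsequence of $(u^N)$ converges a.e. on such a set, and no weak-$*$ limit point of $(u^N)$ is a weak solution.
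\end{corollary}

\begin{proof}
A subsequence of the bounded sequence $(u^N)$ generates a Young measure. The functions $u^N$ satisfy \eqref{e:sys} and the entropy balance exactly, and their data converge uniformly. So we can pass to the limit in both. The other claims follow from Theorem \ref{t:main}.
\end{proof}

We finally turn to the duality scheme of \cite{Br}, with a weight as in \cite{V25}. Fix $T>0$ and a bounded positive function $\mathfrak h$ on $[0,T]$. For $u\in L^1_{loc}([0,T)\times\R^2;\R^6)$ and $\psi\in C_c^\infty([0,T)\times\R^2;\R^6)$ set
$$\mathcal L(u,\psi):=\int_0^T\!\!\int_{\R^2}\Big[\mathfrak h\,\ce(u)+(u-u_0)\cdot\p_t\psi+\sum_j\cf_j(u)\cdot\p_j\psi\Big]\,dx\,dy\,dt\in(-\infty,+\infty].$$
The primal and the dual values are
$$\mathcal I(u_0,T):=\inf_u\sup_\psi\mathcal L(u,\psi),\qquad\mathcal J(u_0,T):=\sup_\psi\inf_u\mathcal L(u,\psi).$$

\begin{corollary}[Infinite duality gap]
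For every $T>0$ and every weight $\mathfrak h$,
$$0\le\mathcal J(u_0,T)\le\int_0^T\mathfrak h\,dt\int_{\R^2}\ce(u_0)\,dx\,dy<\mathcal I(u_0,T)=+\infty .$$
\end{corollary}

\begin{proof}
By Theorem \ref{t:main}, for each $u$ the part of $\mathcal L$ that is linear in $\psi$ is not identically zero. Hence $\mathcal I=+\infty$. The choice $\psi=0$ gives $\mathcal J\ge0$. The smooth solutions $u^N$ conserve the total entropy, so for every $\psi$
$$\mathcal L(u^N,\psi)=\int_0^T\mathfrak h\,dt\int_{\R^2}\ce(u_0^N)\,dx\,dy+\int_{\R^2}(u_0-u_0^N)\cdot\psi(0,\cdot)\,dx\,dy .$$
Letting $N\to\infty$, we obtain the upper bound for $\mathcal J$.
\end{proof}

\begin{remark}[Comparison with \cite{V25}]
For the equations studied in \cite{V25}, a suitable weight closes the duality gap as long as a strong solution exists. For general systems with a convex entropy, the corollary rules out any analogue of this for small H\"older data: neither adapting the weight nor shortening the interval makes the gap finite. An existence theory that covers all such systems and data has to work with relaxed objects, such as subsolutions, measure-valued solutions or dual solutions.
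\end{remark}

\appendix
\section{An approximate Tsirelson equation}\label{a:ts}

The exact relation $w_{n-1}=\mathcal T_nw_n$ is a form of Tsirelson's equation on the circle \cite{Ts,Yor}. The digits $j$ of a point of $(0,1)$ play the role of the noise, and a sequence of measurable functions $w_n$ plays the role of a strong solution. The classical argument tolerates summable errors.

\begin{proposition}\label{p:ts}
Let $M_n\ge2$ be integers, let $\gamma_n\in\R$, and define $\mathcal T_n$ by \eqref{e:T}. There is no sequence of measurable functions $w_n:(0,1)\to\mathbb C$, defined for all large $n$, such that $|w_n|=1$ a.e. and the numbers $\varepsilon_n:=\|w_{n-1}-\mathcal T_nw_n\|_{L^1(0,1)}$ are summable.
\end{proposition}

\begin{proof}
Suppose that such a sequence exists, and fix $n$ with $\sum_{k>n}\varepsilon_k\le\frac12$. For $N\ge n+2$ let $f_N:=\mathcal T_{n+1}\cdots\mathcal T_Nw_N$. Each $\mathcal T_k$ is a linear isometry of $L^1(0,1)$, so $\|w_n-f_N\|_{L^1}\le\frac12$. Consequently,
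\begin{equation}\label{e:half}
\Big|\int_0^1\overline{w_n}\,f_N\,ds\Big|\ge\frac12 .
\end{equation}
The function $\mathcal T_Nw_N$ has zero mean, because $\sum_{j=0}^{M_N-1}e^{2\pi\iu j/M_N}=0$. Divide $(0,1)$ into $M_{n+1}\cdots M_{N-1}$ equal intervals. On each of them, $f_N$ is a constant multiple of a rescaled copy of $\mathcal T_Nw_N$, so it has zero mean there. The length of these intervals tends to zero, and $|f_N|=1$. Hence $f_N\to0$ weakly-$*$ in $L^\infty(0,1)$, which contradicts \eqref{e:half}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} S. Bianchini and A. Bressan. Vanishing viscosity solutions of nonlinear hyperbolic systems. \emph{Ann. of Math.} 161 (2005), 223--342.
\bibitem{BM} D. W. Boutros and S. Markfelder. Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data. arXiv:2606.14308.
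\bibitem{Br} Y. Brenier. The initial value problem for the Euler equations of incompressible fluids viewed as a concave maximization problem. \emph{Comm. Math. Phys.} 364 (2018), 579--605.
\bibitem{B03} A. Bressan. An ill posed Cauchy problem for a hyperbolic system in two space dimensions. \emph{Rend. Sem. Mat. Univ. Padova} 110 (2003), 103--117.
\bibitem{B23} A. Bressan. One dimensional hyperbolic conservation laws: past and future. arXiv:2310.16707.
\bibitem{Daf} C. M. Dafermos. The entropy rate admissibility criterion for solutions of hyperbolic conservation laws. \emph{J. Differential Equations} 14 (1973), 202--212.
\bibitem{DL} C. De Lellis. Blowup of the BV norm in the multidimensional Keyfitz and Kranzer system. \emph{Duke Math. J.} 127 (2005), 313--339.
\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi, Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195 (2010), 225--260.
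\bibitem{Dep} N. Depauw. Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan. \emph{C. R. Math. Acad. Sci. Paris} 337 (2003), 249--252.
\bibitem{DP} R. J. DiPerna. Measure-valued solutions to conservation laws. \emph{Arch. Rational Mech. Anal.} 88 (1985), 223--270.
\bibitem{FKMT} U. S. Fjordholm, R. K\"appeli, S. Mishra and E. Tadmor. Construction of approximate entropy measure valued solutions for hyperbolic systems of conservation laws. arXiv:1402.0909.
\bibitem{FL} K. O. Friedrichs and P. D. Lax. Systems of conservation equations with a convex extension. \emph{Proc. Nat. Acad. Sci. USA} 68 (1971), 1686--1688.
\bibitem{Gl} J. Glimm. Solutions in the large for nonlinear hyperbolic systems of equations. \emph{Comm. Pure Appl. Math.} 18 (1965), 697--715.
\bibitem{Eu} \emph{Global existence of admissible weak solutions for the incompressible Euler equations.} Preprint, arXiv:2612.15427.
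\bibitem{God} S. K. Godunov. An interesting class of quasilinear systems. \emph{Dokl. Akad. Nauk SSSR} 139 (1961), 521--523.
\bibitem{Je} H. K. Jenssen. Blowup for systems of conservation laws. \emph{SIAM J. Math. Anal.} 31 (2000), 894--908.
\bibitem{JMR} J.-L. Joly, G. M\'etivier and J. Rauch. A nonlinear instability for $3\times3$ systems of conservation laws. \emph{Comm. Math. Phys.} 162 (1994), 47--59.
\bibitem{Kato} T. Kato. The Cauchy problem for quasi-linear symmetric hyperbolic systems. \emph{Arch. Rational Mech. Anal.} 58 (1975), 181--205.
\bibitem{KK} B. L. Keyfitz and H. C. Kranzer. Spaces of weighted measures for conservation laws with singular shock solutions. \emph{J. Differential Equations} 118 (1995), 420--451.
\bibitem{Kr} S. N. Kruzhkov. First order quasilinear equations in several independent variables. \emph{Mat. Sb.} 81 (1970), 228--255.
\bibitem{Ra} J. Rauch. BV estimates fail for most quasilinear hyperbolic systems in dimensions greater than one. \emph{Comm. Math. Phys.} 106 (1986), 481--484.
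\bibitem{Ts} B. S. Tsirelson. An example of a stochastic differential equation having no strong solution. \emph{Theory Probab. Appl.} 20 (1975), 416--418.
\bibitem{V25} D. Vorotnikov. Dafermos' principle and Brenier's duality scheme for defocusing dispersive equations. arXiv preprint, January 2025.
\bibitem{V26} D. Vorotnikov. A unified duality framework for barotropic, quantum and Korteweg fluids. arXiv:2602.18917.
\bibitem{W} E. Wiedemann. Existence of weak solutions for the incompressible Euler equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011), 727--730.
\bibitem{Yor} M. Yor. Tsirel'son's equation in discrete time. \emph{Probab. Theory Related Fields} 91 (1992), 135--152.
\end{thebibliography}

\end{document}
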